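\documentclass[12pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage[margin=2.6cm]{geometry}
\title{The spectral edge conjecture for discrete periodic Schr\"odinger operators with large periods}
\author{Claude}
\date{Autonomous unpublished manuscript}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\rk}{\operatorname{rank}}

\begin{document}
\maketitle

\begin{abstract}
We consider Schr\"odinger operators on a connected $\Z^d$-periodic graph, $d\geq2$, with fixed real hopping terms and a potential that is periodic with respect to a sublattice $\Gamma$. We prove the spectral edge conjecture when $\Gamma$ has no short vector: for all potentials outside an algebraic hypersurface, each edge of the spectrum is a non-degenerate extremum of a single band function, attained at one quasi-momentum up to sign. The length threshold depends only on the graph, and the statement is false without it. We also show that band crossings are transversal and that all critical points of simple bands are non-degenerate.
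\end{abstract}

\section{Introduction}
The simplest operator covered by this article is the following. Fix $d\geq2$ and positive integers $q_1,\dots,q_d$, and set $\Gamma=q_1\Z\oplus\dots\oplus q_d\Z$. To a real $\Gamma$-periodic sequence $\omega$ we associate the operator on $\ell^2(\Z^d)$ given by
\begin{equation}\label{simpleop}
(H_\omega u)(x)=\sum_{|y-x|=1}u(y)+\omega_xu(x).
\end{equation}
The potential is a point of $\R^Q$, where $Q=q_1\cdots q_d$. One may think of its coordinates as independent random variables with a density.

For $k\in\R^d$, let $H_\omega(k)$ be the action of \eqref{simpleop} on the sequences satisfying $u(x+\gamma)=e^{ik\cdot\gamma}u(x)$ for $\gamma\in\Gamma$. This is a Hermitian matrix of size $Q$. The quasi-momentum $k$ is always taken modulo $\Gamma^*=\{k;\ k\cdot\Gamma\subset2\pi\Z\}$. The eigenvalues $E_1(k)\leq\dots\leq E_Q(k)$ are the band functions. They are even, and the spectrum of $H_\omega$ is the union of their ranges. A boundary point $E$ of the spectrum is called an \emph{edge}. We say that it is \emph{regular} if it has the three properties below.

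\medskip
\noindent\textbf{(S):} Whenever $E$ is an eigenvalue of $H_\omega(k)$, it is simple.

\noindent\textbf{(I):} There exists $k_0$ such that $E$ is an eigenvalue of $H_\omega(k)$ only for $k=\pm k_0$.

\noindent\textbf{(ND):} The Hessian at $k_0$ of the corresponding band function is definite.
\medskip

Properties of this kind give a meaning to the effective mass. They are the usual hypotheses for Green's function asymptotics and for homogenization near an edge (see \cite{Ku16}). The spectral edge conjecture (\cite[Conjecture 5.25]{Ku16}, \cite[Conjecture 8.5]{Ku23}, and \cite{DKS20} for discrete operators) predicts that, generically, every edge satisfies (S) and (ND) and is attained at isolated points. We prove it for all large periods.

\begin{theo}\label{edgeInt}
There exists $L_0$, depending only on $d$, with the following property. If $\min_iq_i\geq L_0$, there is a non-zero polynomial $\mathcal P$ on $\R^Q$ such that all the edges of $H_\omega$ are regular whenever $\mathcal P(\omega)\neq0$. In particular, they are almost surely regular if the law of $\omega$ has a density.
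\end{theo}

The proof also describes the band functions inside the spectrum.

\begin{theo}\label{bandInt}
In Theorem~\ref{edgeInt}, the polynomial can be chosen so that the following holds when $\mathcal P(\omega)\neq0$. If $d=2$, the band functions never touch, and each is a real analytic Morse function. If $d=3$, there are finitely many crossings, each is double and conical, and all critical points away from them are non-degenerate.
\end{theo}

We will obtain the same conclusions for every sublattice $\Gamma$ without short vectors. Some such condition is needed, and a large index is not enough. To see this, let $\Gamma\subset\Z^2$ be generated by $(1,1)$ and $(p,0)$, with $p\geq2$. The case $p=2$ is the counterexample of Filonov and Kachkovskiy \cite[Section 7]{FK18}. The matrix $H_\omega(k)$ has diagonal $(\omega_0,\dots,\omega_{p-1})$, and its off-diagonal part has norm at most $4$ and vanishes when $k_1+k_2=\pi$. On the open set where $\omega_j>\omega_0+4$ for all $j\neq0$, we get $E_1\leq\omega_0<E_2$. Thus $\omega_0$ is an edge, and it is attained on a whole line.

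\section{Models and main result}
We now describe the general setting, state the theorem that contains Theorems~\ref{edgeInt} and \ref{bandInt}, and compare it with earlier work.

\subsection{Models}
Let $d\geq2$, let $W$ be a finite set and let $\V=\Z^d\times W$. The group $\Z^d$ acts on $\V$ by translations, and $[x]\in\Z^d$ denotes the cell of the vertex $x$. Given a matrix $A=(A(x,y))_{x,y\in\V}$, let $\G$ be the graph on $\V$ in which $x\neq y$ are adjacent when $A(x,y)\neq0$. For $U\subset\V$, we write $\partial U$ for the set of vertices outside $U$ that have a neighbor in $U$. We write $A(U',U)$ for the submatrix with rows in $U'$ and columns in $U$.

Let $\Gamma\subset\Z^d$ be a sublattice of full rank, and let $\ell(\Gamma)$ be the Euclidean length of its shortest non-zero vector. Set $X=\V/\Gamma$. We identify $\omega\in\R^X$ with a $\Gamma$-periodic potential and define
\begin{equation}\label{fullop}
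H_\omega=A+\omega\quad\text{on }\ell^2(\V).
\end{equation}
The matrices $H_\omega(k)$, the band functions and the regular edges are defined as in the introduction. We call an eigenvector of $H_\omega(k)$ a Bloch function, and regard it as a function on $\V$ whose norm is computed over $X$.

A choice of representatives of $X$ turns $H_\omega(k)$ into a matrix whose entries are real linear combinations of the $e^{ik\cdot\gamma}$, $\gamma\in\Gamma$. Another choice conjugates it by a diagonal unitary matrix. If $\Pi$ is an eigenprojector and $\partial_\xi$ is the derivative in $k$ along $\xi\in\R^d$, then $\Pi\,\partial_\xi H_\omega(k)\,\Pi$ does not depend on this choice.

We say that $k$ is \emph{symmetric} if $2k\in\Gamma^*$. A \emph{critical point} is a pair $(k,E)$ such that $E$ is a simple eigenvalue of $H_\omega(k)$ and the band function through it has zero gradient at $k$.

\subsection{Assumptions}
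\noindent\textbf{(H1):} $A$ is real, symmetric and $\Z^d$-invariant, and each of its rows has finitely many non-zero entries.

\noindent\textbf{(H2):} The graph $\G$ is connected.

\medskip
No sign condition is imposed on $A$. The square, honeycomb, kagome and Lieb lattices are included, with any real periodic hopping of finite range that keeps them connected. We denote by $M$ the maximal degree of $\G$, and by $R$ the maximum of $|[x]-[y]|_\infty$ over adjacent vertices $x,y$.

\subsection{Main result}
\begin{theo}\label{main}
Assume (H1) and (H2). There exists $L_0$, depending only on the periodic graph $\G$, such that for every $\Gamma$ with $\ell(\Gamma)\geq L_0$ the following holds for all $\omega\in\R^X$ outside the zero set of a non-zero polynomial.
\begin{enumerate}
\item[(i)] If $k$ is symmetric, the spectrum of $H_\omega(k)$ is simple. If $k$ is arbitrary and $\Pi$ is an eigenprojector of $H_\omega(k)$ of rank $m\geq2$, then $\xi\mapsto\Pi\,\partial_\xi H_\omega(k)\,\Pi$ maps $\R^d$ onto the Hermitian operators on $\operatorname{Ran}\Pi$ modulo scalars. In particular, $m^2-1\leq d$.
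\item[(ii)] The Hessian of the band function is invertible at every critical point.
\item[(iii)] If $(k,E)$ and $(k',E)$ are critical points, then $k'=\pm k$.
\item[(iv)] Every edge is regular.
\end{enumerate}
\end{theo}

Theorem~\ref{edgeInt} is a special case of (iv), and Theorem~\ref{bandInt} follows from (i) and (ii). Indeed, for $d=2$, (i) excludes multiple eigenvalues. For $d=3$, it gives $m=2$, and the two eigenvalues at $k+\xi$ are $E+a\cdot\xi\pm|\Xi\xi|+O(|\xi|^2)$, with $a\in\R^3$ and $\Xi$ an invertible matrix. The crossings are then isolated, hence finite in number by compactness.

The theorem says nothing about a lattice with a short vector. There the conjecture is sometimes false, and we do not decide it, for instance, for \eqref{simpleop} with periods $(3,q)$. We have not tried to optimize $L_0$.

For $-\Delta+V$ on $\R^d$, Klopp and Ralston \cite{KR00} proved that edges are generically simple. In dimension two, Colin de Verdi\`ere \cite{CdV91} treated small potentials, and Filonov and Kachkovskiy \cite{FK18} showed that the extrema are isolated. Parnovski and Shterenberg \cite{PS17} obtained non-degeneracy in dimension two after a small perturbation with a larger period, which depends on the size of the perturbation. The conjecture for $-\Delta+V$ was recently proved in all dimensions by Tao and Yang \cite{TY26}. On the continuum, one has infinitely many parameters and unique continuation. Neither is available on a graph, and the example above shows that the continuum statement does not carry over.

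For discrete operators, Do, Kuchment and Sottile \cite{DKS20} proved that non-degeneracy of the complex critical points is either generic or generically false. They verified it for a graph with two vertices per cell, the edge weights being among the parameters. Faust and Sottile \cite{FS24,FS25} obtained it for further families of graphs. For \eqref{simpleop}, under conditions on the lattice, Liu \cite{L22} and Filonov and Kachkovskiy \cite{FK24} bounded the dimension of the set where an edge is attained. Drouot \cite{D21} showed that crossings in dimension three are generically conical when all the coefficients of the operator may vary. To our knowledge, generic non-degeneracy for all large periods was not known for \eqref{simpleop} in any dimension $d\geq2$.

The idea of the proof comes from Shirley's work on decorrelation estimates for one-dimensional random operators \cite{S14}, which builds on Klopp \cite{K11}. There one must show that the gradients of two eigenvalues with respect to the random variables are unlikely to be colinear. Shirley writes colinearity as a system of quadratic equations on the eigenfunctions and eliminates its few unknowns. He then checks that the resulting analytic condition is not trivial by taking large couplings, beyond the support of the distribution, for which solutions do not oscillate.

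We apply this scheme to the gradients of a band function at two nearby quasi-momenta. In \cite{S14} the unknowns are few because the equation is an ordinary differential equation. Here we freeze the quasi-momentum and the energy, at the cost of giving up $2d+1$ values of the potential. These sites act as a bounded number of sources, and all other values of the potential remain free. We use large couplings to make waves from the sources interfere after traveling around the torus $X$ along two different routes. The passage from independence of gradients to genericity is the transversality method of Uhlenbeck \cite{U76}. Quadratic relations between eigenfunctions are excluded on the continuum, by other means, in \cite{GK24}.

\section{Proof of Theorem~\ref{main}}
Let $E$ be an eigenvalue of $H_\omega(k)$ of multiplicity $m$. For nearby values of $(\omega,k)$, choose an analytic orthonormal basis $\varphi_1,\dots,\varphi_m$ of the spectral subspace of the $m$ eigenvalues close to $E$. Define the reduced matrix $h=(\langle\varphi_i,H_\omega(k)\varphi_j\rangle)_{i,j}$. At any point where $h$ is scalar, we have
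\begin{equation}\label{grad}
\partial_{\omega_x}h=\big(\overline{\varphi_i(x)}\varphi_j(x)\big)_{i,j},\qquad
\partial_\xi h=\big(\langle\varphi_i,\partial_\xi H_\omega(k)\varphi_j\rangle\big)_{i,j}.
\end{equation}
When $m=1$, we write $E(k)$ for the eigenvalue and $\rho_k=|\varphi_1|^2\in\R^X$. Thus $\nabla_\omega E(k)=\rho_k$. The theorem is a consequence of the following non-colinearity statement.

\begin{lem}\label{coli}
There exists $L_0$, depending only on $\G$, such that if $\ell(\Gamma)\geq L_0$, there is an open set $\mathcal O\subset\R^X$ of full measure on which none of the following occurs, for any $k,k'$, any $E\in\R$ and any $\xi\in\R^d\setminus\{0\}$.
\begin{enumerate}
\item[(R1)] $k$ is not symmetric, and $\sum a_{ij}\varphi_i\overline{\varphi_j}\equiv0$ for a basis $(\varphi_i)$ of $\ker(H_\omega(k)-E)$ and a Hermitian matrix $a\neq0$.
\item[(R2)] $k$ is not symmetric, $E$ is a simple eigenvalue of $H_\omega(k)$, $\partial_\xi E(k)=0$ and $\partial_\xi\rho_k=0$.
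\item[(R3)] $k$ is symmetric, $E$ is a simple eigenvalue of $H_\omega(k)$, $\partial_\xi E(k)=\partial_\xi^2E(k)=0$ and $\partial_\xi^2\rho_k=0$.
\item[(R4)] $k'\neq\pm k$, $E$ is a simple eigenvalue of both $H_\omega(k)$ and $H_\omega(k')$, and the two gradients $\rho_k$ and $\rho_{k'}$ are equal.
\end{enumerate}
\end{lem}

This lemma is proved in Subsection~\ref{subcoli}. We first deduce the theorem. The set where one of (i)--(iii) fails is semi-algebraic (see Appendix~\ref{semialg}). To place it in an algebraic hypersurface, it is enough to show that it has measure zero.

\medskip\noindent\emph{Proof of (i).} Fix a symmetric $k$, and take an open set of potentials on which the number of distinct eigenvalues of $H_\omega(k)$ is maximal. The multiplicities are locally constant there, so each reduced matrix is identically scalar. If $m\geq2$, \eqref{grad} gives $\overline{\varphi_1}\varphi_2\equiv0$ and $|\varphi_1|\equiv|\varphi_2|$, which is impossible. Hence the discriminant of $H_\omega(k)$ is a non-zero polynomial in $\omega$.

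Now let $\omega\in\mathcal O$ and let $k$ be non-symmetric. At a point where $h$ is scalar, \eqref{grad} and the absence of (R1) show that $d_\omega h$ is onto the Hermitian matrices. By the parametric transversality theorem, for almost every $\omega$ in the domain of $h$, the map $k\mapsto h(\omega,k)$ is transversal to the scalar matrices. By \eqref{grad}, this is the surjectivity stated in (i). For each $m$, countably many reduced matrices account for all eigenvalues of multiplicity $m$, so (i) holds almost everywhere.

\medskip\noindent\emph{Proof of (ii).} Consider the map $(\omega,k)\mapsto\nabla_kE_n(k)$ on the open set where $\omega\in\mathcal O$, $k$ is not symmetric and $E_n(k)$ is simple. Its differential in $\omega$ is $w\mapsto(\langle w,\partial_{k_i}\rho_k\rangle)_{i\leq d}$. At a zero of the map this differential is onto, as (R2) does not occur. So for almost every $\omega$, zero is a regular value of $k\mapsto\nabla_kE_n(k)$.

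Next fix a symmetric $k$. Where $E_n(k)$ is simple, it is critical by evenness. Let $\mathcal H(\omega)$ be its Hessian. Suppose that the semi-algebraic set $\{\det\mathcal H=0\}$ has an interior point. On a smaller open subset of $\mathcal O$, the rank of $\mathcal H$ is constant, and we can choose an analytic $\xi(\omega)\neq0$ with $\mathcal H\xi=0$. Differentiating $\langle\xi,\mathcal H\xi\rangle=0$ with respect to $\omega_x$ gives $\partial_\xi^2\rho_k(x)=0$ for every $x$. This is (R3), a contradiction.

\medskip\noindent\emph{Proof of (iii).} By (ii) and the implicit function theorem, the critical points are locally analytic functions of $\omega$, on an open subset of $\mathcal O$ of full measure. The gradient of a critical value is $\rho_k$. Suppose that two critical values coincide at some $\omega$, with $k'\neq\pm k$. As (R4) does not occur, their difference has a non-zero gradient, so it vanishes only on a hypersurface near $\omega$. Countably many such hypersurfaces contain all these potentials.

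\medskip\noindent\emph{Proof of (iv).} Assume (i)--(iii). Let $E$ be an edge, say with a gap just below it, and let $E$ be an eigenvalue of $H_\omega(k)$. The matrix $h-E$ is non-negative near $k$ and vanishes at $k$. So its derivatives in $k$ vanish at that point, and (i) forces $m=1$. This is (S). Moreover $(k,E)$ is a critical point and a local minimum, so (ii) gives (ND) and (iii) gives (I). An edge with a gap just above it is treated in the same way. \qed

\subsection{Proof of Lemma~\ref{coli}}\label{subcoli}
Set
\[
\nu=2d+1,\qquad N=\nu(2\nu+1).
\]
By Hermite's inequality (see \cite{C71}), $\Gamma$ has a basis $\gamma_1,\dots,\gamma_d$ with $\prod|\gamma_i|\leq c_d\operatorname{covol}(\Gamma)$. The vectors of the dual basis, defined by $\tau_i\cdot\gamma_j=\delta_{ij}$, then satisfy $|\tau_i|\leq c_d/|\gamma_i|\leq c_d/\ell(\Gamma)$. Let
\[
\mathcal S=\{\gamma_i\}\cup\{\gamma_i+\gamma_j;\ i<j\}.
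\]
Replacing $\gamma_i$ by $\gamma_i+\gamma_j$ replaces $\tau_j$ by $\tau_j-\tau_i$. So every $\gamma\in\mathcal S$ is the first vector of a basis of $\Gamma$ whose dual vectors have length at most $2c_d/\ell(\Gamma)$.

We next explain how a Bloch function is recovered from a few sources. Let $T\subset\V$ be a finite set such that $T\cup\partial T$ injects into $X$, and let $F$ be the complement in $X$ of the image of $T$. Let $r=\rk A(\partial T,T)$ and factor
\[
A(\partial T,T)=JS,
\]
where $J$ and $S$ are real, $S$ has $r$ rows, and both have rank $r$.

For $k\in\C^d$, let $H^F(k)$ be the compression of $H_\omega(k)$ to the quasi-periodic functions that vanish on $T+\Gamma$. It depends only on $\omega_F=(\omega_x)_{x\in F}$. For $f\in\C^r$, let $J_kf$ be the quasi-periodic function equal to $Jf$ on $\partial T$ and to zero outside $\partial T+\Gamma$. When $H^F(k)-E$ is invertible, we define row vectors $P_x(k)\in\C^r$ by
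\begin{equation}\label{poisson}
P_x(k)f=-\big((H^F(k)-E)^{-1}J_kf\big)(x),\qquad x\notin T+\Gamma.
\end{equation}
They are rational in $\omega_F$ and holomorphic in $k$. For real $k$ and $\omega$, we have $P_x(-k)=\overline{P_x(k)}$. If $\varphi$ is a Bloch function at $(k,E)$, we call $f=S\varphi|_T$ its \emph{source}. The eigenvalue equation on $F$ then reads $\varphi(x)=P_x(k)f$.

The next proposition describes $P$ at large couplings. Its proof is the object of Subsection~\ref{sublarge}.

\begin{prop}\label{large}
There exists $L_0\geq\nu$, depending only on $\G$, such that the following holds if $\ell(\Gamma)\geq L_0$. For every $\gamma\in\mathcal S$ and every $T_0\subset X$ with $\nu$ elements, there are a finite set $T\subset\V$ and vertices $x_1,\dots,x_N\notin T+\Gamma$ with two properties.
\begin{enumerate}
\item[(a)] $T\cup\partial T$ injects into $X$, the image of $T$ contains $T_0$, and $1\leq r\leq\nu$.
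\item[(b)] For every $E\in\R$ and all row vectors $\sigma_j,\sigma_j'\in\R^r$, there are potentials $\omega_F^\varepsilon\in\R^F$ for which, as $\varepsilon\to0^+$,
\begin{equation}\label{limit}
\varepsilon^{-1}P_{x_j}(k)\longrightarrow\sigma_j+e^{-ik\cdot\gamma}\sigma_j',\qquad j=1,\dots,N,
\end{equation}
uniformly on compact subsets of $\C^d$. On each such subset, $H^F(k)-E$ is invertible for small $\varepsilon$.
\end{enumerate}
\end{prop}

Note that $|X|\geq\ell(\Gamma)\geq\nu$, because $\Gamma$ contains the first coordinate vector multiplied by the index of $\Gamma$. Fix a set $T$ for each of the finitely many pairs $(\gamma,T_0)$. Let $\mathcal N\subset\R^X$ be the set of potentials for which $H_\omega$ has an eigenfunction supported in one of these sets. By Lemma~\ref{compact}, $\mathcal N$ is semi-algebraic and has measure zero.

Suppose that $\omega\notin\mathcal N$, that $k$ is real and that $H^F(k)-E$ is invertible. Then
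\begin{equation}\label{inj}
\text{the map }\varphi\mapsto f\text{ is injective on }\ker(H_\omega(k)-E).
\end{equation}
Indeed, if $f=0$, then $\varphi$ vanishes outside $T+\Gamma$ and $A(\partial T,T)\varphi|_T=0$. So $\mathbf 1_T\varphi$ solves the eigenvalue equation on $\V$, and it must be zero.

Each of (R1)--(R4) is a semi-algebraic condition on $\omega$ and on a parameter $p$, which is $(k,E)$, $(k,\xi,E)$ or $(k,k',E)$. The parameter ranges over a set of dimension at most $\nu$. By Lemma~\ref{fiber}, it is enough to prove the following.

\medskip
\noindent\textbf{Claim.} \emph{Fix one of the four conditions, a value of $p$, and $T_0\subset X$ with $\nu$ elements. The projection on $\R^{X\setminus T_0}$ of the set of $\omega\notin\mathcal N$ satisfying the condition at $p$ has empty interior.}
\medskip

\noindent\emph{Step 1: choice of $\gamma$.} We choose $\gamma\in\mathcal S$ so that, with $\alpha=k\cdot\gamma$, $\alpha'=k'\cdot\gamma$ and $\eta=\xi\cdot\gamma$, we have
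\begin{equation}\label{choice}
\sin\alpha\neq0,\qquad\eta\sin\alpha\neq0,\qquad\eta\neq0,\qquad\cos\alpha\neq\cos\alpha'
\end{equation}
in the cases (R1), (R2), (R3), (R4) respectively. For (R1) and (R3), one of the $\gamma_i$ works. For (R2), pick $i$ and $j$ with $\xi\cdot\gamma_i\neq0$ and $\sin(k\cdot\gamma_j)\neq0$. If neither $\gamma_i$ nor $\gamma_j$ works, then $\sin(k\cdot\gamma_i)=0$ and $\xi\cdot\gamma_j=0$, so $\gamma_i+\gamma_j$ works. For (R4), suppose that the cosines agree on all of $\mathcal S$. Then $\sin(k\cdot\gamma_i)\sin(k\cdot\gamma_j)=\sin(k'\cdot\gamma_i)\sin(k'\cdot\gamma_j)$ for all $i,j$. The two vectors of sines therefore agree up to a global sign, and $k'=\pm k$, which is excluded.

Let $T$ be the set attached to $(\gamma,T_0)$. Since $F\subset X\setminus T_0$, it suffices to show that the projection on $\R^F$ has empty interior. We may discard the proper algebraic set of $\omega_F$ for which $H^F(k)-E$, or $H^F(k')-E$ in case (R4), is not invertible.

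\medskip\noindent\emph{Step 2: linearization.} For a complex $r\times r$ matrix $B$, define
\[
q(k,B)=\big(P_{x_j}(k)\,B\,P_{x_j}(-k)^{\mathsf T}\big)_{1\leq j\leq N}\in\C^N.
\]
If $\varphi_1,\varphi_2$ are Bloch functions at $(k,E)$ with sources $f_1,f_2$, then $q(k,f_1f_2^*)$ lists the values of $\varphi_1\overline{\varphi_2}$ at the $x_j$. Write $[t^n]$ for the coefficient of $t^n$ in a Taylor series at $0$. In the four cases, we consider the following linear map $\mathcal L(\omega_F)$ and Zariski closed cone $\mathcal C$:
\[
\begin{array}{lll}
\text{(R1)}&q(k,B),&B\text{ arbitrary};\\[2pt]
\text{(R2)}&[t]\,q(k+t\xi,B_0+tB_1),&\rk B_0\leq1;\\[2pt]
\text{(R3)}&[t^2]\,q(k+t\xi,B_0+tB_1+t^2B_2),\quad&B_0,B_2\text{ symmetric},\ B_1\text{ antisymmetric};\\[2pt]
\text{(R4)}&q(k,B)-q(k',B'),&\rk B\leq1,\ \rk B'\leq1.
\end{array}
\]
We check that the condition produces a non-zero element of $\mathcal C\cap\ker\mathcal L(\omega_F)$ when $\omega\notin\mathcal N$.

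For (R1), take $B=\sum a_{ij}f_if_j^*$. It is not zero, because the $f_i$ are linearly independent by \eqref{inj}. For (R4), take $B=ff^*$ and $B'=f'f'^*$, where $f,f'$ are the sources of the two normalized Bloch functions.

For (R2) and (R3), let $\varphi_t$ be a normalized Bloch function of the band at $k+t\xi$, analytic in $t$. Let $f_t$ be its source and $B(t)=f_tf_t^*=\sum B_nt^n$. Then $B_0$ has rank one by \eqref{inj}. The equation on $F$ gives
\[
\varphi_t(x_j)=P_{x_j}(k+t\xi)f_t+O(|E(k+t\xi)-E|).
\]
Hence $(\rho_{k+t\xi}(x_j))_j=q(k+t\xi,B(t))$, up to an error $O(t^2)$ in case (R2) and $O(t^3)$ in case (R3). So the Taylor coefficients of $B(t)$ lie in the kernel. In case (R3), $\overline{\varphi_t}$ is a multiple of $\varphi_{-t}$, since $k$ is symmetric. Thus $B(-t)=B(t)^{\mathsf T}$, and $B_0,B_1,B_2$ have the required symmetries.

\medskip\noindent\emph{Step 3: large couplings.} Let $(e_a)$ be the canonical basis of $\R^{2r}$. In Proposition~\ref{large}, let the vectors $(\sigma_j,\sigma_j')$ run through all the $e_a$ and $e_a+e_b$, $a<b$. This is possible since $r(2r+1)\leq N$. A complex quadratic form that vanishes on these vectors is zero.

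By \eqref{limit} and Cauchy's estimates, $\varepsilon^{-2}\mathcal L(\omega_F^\varepsilon)$ converges to a map $\mathcal L_\infty$. It is obtained by replacing $q(k,B)$ with the values at the $(\sigma_j,\sigma'_j)$ of the quadratic form
\[
(\sigma+e^{-i\alpha}\sigma')B(\sigma+e^{i\alpha}\sigma')^{\mathsf T}
=\sigma B^s\sigma^{\mathsf T}+\sigma'B^s\sigma'^{\mathsf T}+2\sigma\big(\cos\alpha\,B^s+i\sin\alpha\,B^a\big)\sigma'^{\mathsf T}.
\]
Here $B^s$ and $B^a$ are the symmetric and antisymmetric parts of $B$. This form determines, linearly, the three matrices $B^s$, $\cos\alpha\,B^s$ and $\sin\alpha\,B^a$. We deduce from \eqref{choice} that $\mathcal C\cap\ker\mathcal L_\infty=\{0\}$, using that an antisymmetric matrix of rank at most one is zero.
\begin{itemize}
\item In case (R1), an element of the kernel satisfies $B^s=0$ and $\sin\alpha\,B^a=0$. So $B=0$.
\item In case (R2), it satisfies
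\[
B_1^s=0,\qquad\cos\alpha\,B_1^s-\eta\sin\alpha\,B_0^s=0,\qquad\sin\alpha\,B_1^a+\eta\cos\alpha\,B_0^a=0.
\]
So $B_0^s=0$, hence $B_0=0$, and then $B_1=0$.
\item In case (R3), $\sin\alpha=0$ and $\cos\alpha=\pm1$. We obtain $B_2=0$, $B_2-\eta^2B_0/2=0$ and $\eta B_1=0$. So the three matrices vanish.
\item In case (R4), $B^s=B'^s$ and $\cos\alpha\,B^s=\cos\alpha'\,B'^s$. So $B^s=B'^s=0$, hence $B=B'=0$.
\end{itemize}
By Lemma~\ref{elim}, the real $\omega_F$ with $\mathcal C\cap\ker\mathcal L(\omega_F)\neq\{0\}$ lie in a proper algebraic set. Together with Step 2, this proves the claim.

Thus the potentials for which one of (R1)--(R4) occurs lie in a semi-algebraic set of dimension less than $|X|$. We take for $\mathcal O$ the complement of its closure. \qed

\subsection{Proof of Proposition~\ref{large}}\label{sublarge}
We cut the torus $X$ open with walls of very large potential, so that the sources lie in a box where the quasi-momentum plays no role. We then place $N$ bridges across one wall. Each bridge is weakly coupled to the box on both sides, and $x_j$ is a vertex of the $j$-th bridge.

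Let $K$ and $s$ be the constants of Lemma~\ref{isop} for $b=2M^2\nu$, and let $\delta=1/(10(N+1))$. Complete $\gamma$ into a basis of $\Gamma$, with $\gamma$ first, whose dual vectors $\tau_i$ have length at most $2c_d/\ell(\Gamma)$. Define an affine bijection of $\R^d$ by $\theta(y)=(\tau_i\cdot y+a_i)_{i\leq d}$, and set $\theta(x)=\theta([x])$ for $x\in\V$. Translation by $\Gamma$ becomes translation by $\Z^d$, and $\gamma$ corresponds to $(1,0,\dots,0)$. We choose $L_0\geq\nu$, depending only on $\G$, so that
\begin{equation}\label{lip}
|y-y'|_\infty\leq s+R(K+1)\quad\Longrightarrow\quad|\theta(y)-\theta(y')|_\infty\leq\delta/4.
\end{equation}
Any $\nu$ points on $\R/\Z$ leave a gap of length at least $1/\nu\geq20\delta$. We can therefore choose the $a_i$, and lift $T_0$ to $\V$, so that $\theta(T_0)\subset[10\delta,1-10\delta]^d$.

\medskip\noindent\emph{Step 1: the sources.} Define
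\begin{equation}\label{mincut}
r=\min\{\rk A(\V\setminus U,U);\ T_0\subset U\subset\V,\ U\text{ finite}\}.
\end{equation}
Taking $U=T_0$ gives $r\leq\nu$, and (H2) gives $r\geq1$. Let $T$ be a minimizer. Removing a connected component of $T$ does not increase the rank, so we may assume that every component meets $T_0$.

By Lemma~\ref{match}, at most $b$ edges leave $T$. We apply Lemma~\ref{isop}(ii) with $D'=\V$ and a curve starting far from $T$, and find that each component of $T$ has at most $K$ vertices. By \eqref{lip}, $\theta(T\cup\partial T)\subset[9\delta,1-9\delta]^d$. This proves (a).

\medskip\noindent\emph{Step 2: the box and the bridges.} Let $D=\{x\in\V;\ \theta(x)\in[\delta,1-\delta]^d\}$. By \eqref{lip}, its translates by $\Gamma$ are disjoint and not adjacent. For $1\leq j\leq N$, let
\[
\beta_j=[-3\delta,3\delta]\times[10j\delta-\delta,10j\delta+\delta]\times[\tfrac12-\delta,\tfrac12+\delta]^{d-2}.
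\]
By Lemma~\ref{isop}(i), \eqref{lip} and the convexity of $\beta_j$, there is a finite connected set $Z_j\subset\V$ which contains all the vertices with $\theta(x)\in\beta_j$, and such that $\theta$ maps $\bar Z_j:=Z_j\cup\partial Z_j$ into the $\delta$-neighborhood of $\beta_j$ for the sup norm. Fix $x_j\in Z_j$.

The sets $\bar Z_j+\gamma'$, for $j\leq N$ and $\gamma'\in\Gamma$, are pairwise disjoint and not adjacent. They can meet $D$ only if $\gamma'\in\{0,\gamma\}$. Define
\[
\Lambda=D\setminus\bigcup_j\big(\bar Z_j\cup(\bar Z_j+\gamma)\big),\qquad
C_j=\partial Z_j\cap D,\qquad C_j'=(\partial Z_j+\gamma)\cap D.
\]
Then $T\cup\partial T\subset\Lambda$, and no vertex of $Z_j+\Gamma$ belongs to $\Lambda$ or is adjacent to it. The sets $C_j$ and $C_j'-\gamma$ are disjoint subsets of $\partial Z_j$.

For a finite set $U\subset\V$, let $H^U$ be the real matrix $A(U,U)+\omega$. When $H^{\Lambda\setminus T}-E$ is invertible, set $u_f=-(H^{\Lambda\setminus T}-E)^{-1}Jf$, extended by zero to $\V$. Define real row vectors $\Phi_p$ by
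\[
\Phi_pf=(Au_f)(p),\qquad p\in C_j\cup C_j'.
\]

\begin{lem}\label{visible}
For $(\omega_x)_{x\in\Lambda\setminus T}$ outside an algebraic hypersurface, $H^{\Lambda\setminus T}-E$ is invertible and, for every $j$, each of the families $(\Phi_p)_{p\in C_j}$ and $(\Phi_p)_{p\in C_j'}$ spans $\R^r$.
\end{lem}
\begin{proof}
We treat $C_j$; the other family is handled by exchanging $\theta_1$ and $1-\theta_1$. Let $D'=\Lambda\cup(\bar Z_j\cap D)$. We first show that
\begin{equation}\label{allcuts}
\rk A(D'\setminus U,U)\geq r\qquad\text{whenever }T\subset U\subset\Lambda.
\end{equation}
Suppose that this fails for some $U$. By Lemma~\ref{match}, at most $b$ edges join $U$ to $D'\setminus U$. Let $x\in T_0$. In the coordinates $\theta$, consider the broken line from $(2\delta,10j\delta,\frac12,\dots,\frac12)$ to $(10\delta,10j\delta,\frac12,\dots,\frac12)$ and then to $\theta(x)$. Every vertex whose image is within $\delta/2$ of this line belongs to $D'$. Every vertex whose image is within $\delta/2$ of its starting point belongs to $Z_j$, hence not to $U$. By \eqref{lip} and Lemma~\ref{isop}(ii), the component of $x$ in $U$ has at most $K$ vertices.

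Let $U_1$ be the union of the components of $U$ that meet $T_0$. By \eqref{lip}, $\partial U_1\subset\Lambda$, and therefore $\partial U_1\subset D'\setminus U$. So $\rk A(\V\setminus U_1,U_1)\leq\rk A(D'\setminus U,U)<r$. This contradicts \eqref{mincut} and proves \eqref{allcuts}.

Let $\mathcal K(\omega)$ be the space of real functions $u$ supported in $\Lambda$ such that $(A+\omega-E)u=0$ on $D'\setminus T$. By Lemma~\ref{cutrank} and \eqref{allcuts}, $\dim\mathcal K(\omega)\leq|T|-r$ outside an algebraic hypersurface. But $\mathcal K(\omega)$ contains $\ker S\subset\R^T$, whose dimension is $|T|-r$. So the two spaces are equal.

Suppose now that $f\in\R^r$ satisfies $\Phi_pf=0$ for all $p\in C_j$, and choose $v\in\R^T$ with $Sv=f$. The function $v+u_f$ satisfies the equation on $\Lambda\setminus T$ by the definition of $u_f$. It satisfies it on $C_j$ by assumption, and on $Z_j\cap D$ because these vertices have no neighbor in $\Lambda$. Hence $v+u_f\in\mathcal K(\omega)=\ker S$, and $f=Sv=0$.
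\end{proof}

\noindent\emph{Step 3: the potential.} Fix $\omega$ on $\Lambda\setminus T$ as in Lemma~\ref{visible}. By Lemma~\ref{nozero}, we can fix $\omega$ on each $Z_j$ so that $H^{Z_j}-E$ is invertible and
\[
g_p:=\big((H^{Z_j}-E)^{-1}A(Z_j,\{p\})\big)(x_j)\neq0\qquad\text{for all }p\in\partial Z_j.
\]
Let $I\subset F$ be the image of $(\Lambda\setminus T)\cup\bigcup_jZ_j$, and let $Y=F\setminus I$. The sets $\partial Z_j$ inject into $Y$, with disjoint images. For real numbers $(s_p)_{p\in Y}$ to be chosen, and small $\varepsilon>0$, put
\[
\omega_p^\varepsilon=\frac1{\varepsilon s_p+\varepsilon^2},\qquad p\in Y.
\]

Decompose $H^F(k)-E$ into blocks according to $F=I\cup Y$. Take $\Lambda\setminus T$ and the $Z_j$ as representatives of $I$. The block on $I$ is then the direct sum of $H^{\Lambda\setminus T}-E$ and of the $H^{Z_j}-E$. It is independent of $k$ and $\varepsilon$, and we call its inverse $G$. The inverse of the block on $Y$ is $\varepsilon\operatorname{diag}(s_p)+O(\varepsilon^2)$, uniformly for $k$ in a compact subset of $\C^d$.

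By the Schur complement formula, $H^F(k)-E$ is invertible for small $\varepsilon$. As $J_kf$ is supported in the image of $\Lambda\setminus T$, the restriction to $I$ of $-(H^F(k)-E)^{-1}J_kf$ equals
\[
u_f+\varepsilon\,G\,A_{IY}(k)\operatorname{diag}(s_p)A_{YI}(k)\,u_f+O(\varepsilon^2),
\]
where $A_{IY}(k)$ and $A_{YI}(k)$ are the off-diagonal blocks. Let $\tilde u_f$ be the quasi-periodic extension of $u_f$. It vanishes at $x_j$, so
\[
P_{x_j}(k)f=\varepsilon\sum_{p\in\partial Z_j}g_ps_p\,(A\tilde u_f)(p)+O(\varepsilon^2).
\]
For $p\in C_j$, we have $(A\tilde u_f)(p)=\Phi_pf$. For $p\in C_j'-\gamma$, we have $(A\tilde u_f)(p)=e^{-ik\cdot\gamma}\Phi_{p+\gamma}f$. We set $s_p=0$ for every other $p$, and obtain
\[
\varepsilon^{-1}P_{x_j}(k)\longrightarrow\sum_{p\in C_j}g_ps_p\Phi_p+e^{-ik\cdot\gamma}\sum_{p\in C_j'-\gamma}g_ps_p\Phi_{p+\gamma}.
\]
The $g_p$ are non-zero, and the $2N$ sums involve disjoint sets of variables $s_p$. By Lemma~\ref{visible}, these variables can be chosen so that the sums equal $\sigma_j$ and $\sigma_j'$. This proves (b). \qed

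\appendix
\section{Semi-algebraic sets}\label{semialg}
We use the following facts from \cite[Chapter 2 and Section 9.3]{BCR98}. Sets defined from semi-algebraic sets by first-order formulas are semi-algebraic. For a semi-algebraic subset of $\R^n$, four properties are equivalent: it has dimension less than $n$; it has empty interior; it has measure zero; it lies in the zero set of a non-zero polynomial. Taking the closure preserves the dimension, and projecting does not increase it. Finally, if a semi-algebraic set is mapped semi-algebraically to a set of dimension at most $\nu$, with fibers of dimension at most $\mu$, then its dimension is at most $\nu+\mu$.

In the coordinates $\cos(k\cdot\gamma_i)$ and $\sin(k\cdot\gamma_i)$, the entries of $H_\omega(k)$ are polynomials and $\partial_\xi$ is a polynomial vector field. The eigenvalues, the eigenprojectors and the derivatives of the simple ones are thus semi-algebraic in $(\omega,k,\xi)$. So are all the conditions considered in Section 3.

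\begin{lem}\label{fiber}
Let $\Sigma\subset\Theta\times\R^n$ be semi-algebraic, with $\Theta$ semi-algebraic and $\dim\Theta\leq\nu\leq n$. Suppose that for every $p\in\Theta$, the image of the fiber $\Sigma_p$ under any projection forgetting $\nu$ coordinates has empty interior. Then the projection of $\Sigma$ on $\R^n$ has dimension less than $n$.
\end{lem}
\begin{proof}
If $\dim\Sigma_p\geq n-\nu$, then $\Sigma_p$ contains a smooth submanifold of dimension $n-\nu$. Some $n-\nu$ of the coordinates form a local chart on it, contrary to the assumption. So all fibers have dimension at most $n-\nu-1$, and $\dim\Sigma\leq n-1$.
\end{proof}

\begin{lem}\label{elim}
Let $O\subset\C^n$ be the complement of the zero set of a non-zero polynomial. Let $\mathcal L$ be a matrix of rational functions that are regular on $O$, and let $\mathcal C$ be a Zariski closed cone. Suppose that $\omega^\varepsilon\in O$ and $\varepsilon^{-2}\mathcal L(\omega^\varepsilon)\to\mathcal L_\infty$, with $\mathcal C\cap\ker\mathcal L_\infty=\{0\}$. Then $\{\omega\in O;\ \mathcal C\cap\ker\mathcal L(\omega)\neq\{0\}\}$ lies in the zero set of a non-zero polynomial.
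\end{lem}
\begin{proof}
This set is Zariski closed in $O$, because projective varieties are complete. By compactness of the unit sphere of $\mathcal C$, it does not contain $\omega^\varepsilon$ for small $\varepsilon$.
\end{proof}

\section{Solutions for a generic potential}
The first lemma is in the spirit of the rank formulas for mixed matrices \cite{M00}. We include a direct proof.

\begin{lem}\label{cutrank}
Let $T\subset\Lambda\subset D'$ be finite subsets of $\V$, and let $E\in\R$. For $\omega\in\R^{\Lambda\setminus T}$, let $\mathcal K(\omega)$ be the space of functions $u$ supported in $\Lambda$ such that $(A+\omega-E)u=0$ on $D'\setminus T$. There is a set $U$ with $T\subset U\subset\Lambda$ such that, outside an algebraic hypersurface,
\[
\dim\mathcal K(\omega)\leq|T|-\rk A(D'\setminus U,U).
\]
\end{lem}
\begin{proof}
Regard the $\omega_y$ as indeterminates, and let $\mathcal K$ be the space of solutions over the field $\R(\omega)$. Its dimension is that of $\mathcal K(\omega)$ outside a hypersurface. Let $U$ be the union of $T$ and of the supports of the elements of $\mathcal K$.

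For $y\in U\setminus T$, choose $u\in\mathcal K$ with $u(y)=1$ and set $v_y=\partial u/\partial\omega_y$. Then $v_y$ is supported in $U$, and $(A+\omega-E)v_y=-\mathbf 1_{\{y\}}$ on $D'\setminus T$. So the $v_y$, together with a basis of $\mathcal K$, are linearly independent over $\R(\omega)$. All these vectors belong to the kernel of $A(D'\setminus U,U)$. Hence $\dim\mathcal K+|U|-|T|\leq|U|-\rk A(D'\setminus U,U)$.
\end{proof}

\begin{lem}\label{nozero}
Let $Z\subset\V$ be finite and connected, and let $a\in\R^Z\setminus\{0\}$. No coordinate of $(H^Z-E)^{-1}a$ vanishes identically as a rational function of $\omega$.
\end{lem}
\begin{proof}
Work over $\R(\omega)$. Let $G=(H^Z-E)^{-1}$, and let $U\neq\emptyset$ be the support of $u=Ga$. For $y\in U$, the vector $\partial u/\partial\omega_y=-u(y)\,G\mathbf 1_{\{y\}}$ is supported in $U$. So $G$ preserves the space of vectors supported in $U$, and so does $G^{-1}$. Thus no edge joins $U$ to $Z\setminus U$, and $U=Z$.
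\end{proof}

The last lemma is an elementary case of the generic absence of flat bands, proved by Faust and Kachkovskiy \cite{FaK25}.

\begin{lem}\label{compact}
Let $T\subset\V$ be a finite set that injects into $X$. The potentials $\omega\in\R^X$ for which $H_\omega$ has an eigenfunction supported in $T$ form a semi-algebraic set of dimension less than $|X|$.
\end{lem}
\begin{proof}
We may take the eigenfunction $u$ real, and fix its exact support $U\subset T$. By (H2), there is a vertex $y\in\partial U$. The equation at $y$ is a non-trivial linear condition on $u$. Up to a scalar, $u$ therefore lies in a set of dimension at most $|U|-2$. Since $\omega_x=E-(Au)(x)/u(x)$ for $x\in U$, the vector $(\omega_x)_{x\in U}$ lies in a set of dimension at most $|U|-1$.
\end{proof}

\section{Small cuts in periodic graphs}
\begin{lem}\label{match}
If $U,U'\subset\V$ are disjoint and $\rk A(U',U)\leq\nu$, then at most $2M^2\nu$ edges join $U$ to $U'$.
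\end{lem}
\begin{proof}
Consider the bipartite graph formed by these edges. Select an edge $xx'$, delete the at most $2M^2$ edges that have an endpoint adjacent to $x$ or $x'$ in this graph, and repeat. The selected edges give an invertible diagonal submatrix of $A(U',U)$. So the process stops after at most $\nu$ steps.
\end{proof}

We will use the edge-isoperimetric inequality of Bollob\'as and Leader \cite{BL91}, in the following weak form. A set $\Omega$ that contains at most half of a cube of $\Z^d$ is joined to the rest of the cube by at least $|\Omega|^{1-1/d}$ edges. As $d\geq2$, this number is at least $|\Omega|^{1/2}$.

\begin{lem}\label{isop}
For every integer $b\geq1$ there exist $K$ and $s$, depending only on $\G$ and $b$, with the following properties. Distances are measured in the sup norm.
\begin{enumerate}
\item[(i)] Any two vertices $x,y$ are joined by a path whose cells stay within distance $s$ of the segment from $[x]$ to $[y]$.
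\item[(ii)] Let $x\in U\subset D'\subset\V$, with at most $b$ edges between $U$ and $D'\setminus U$. Suppose that there is a continuous curve in $\R^d$ ending at $[x]$, such that $D'$ contains every vertex whose cell is within distance $s$ of the curve, and $U$ contains no vertex whose cell is within distance $s$ of its starting point. Then the connected component of $x$ in $U$ has at most $K$ vertices.
\end{enumerate}
\end{lem}
\begin{proof}
Fix $w_0\in W$ and let $o_n=(n,w_0)$. By (H2), we can choose paths from $o_0$ to each $o_{e_i}$, where $(e_i)$ is the canonical basis of $\Z^d$, and from $o_0$ to each $(0,w)$. Let $m_0$ bound their lengths. We call their translates the reference paths. Each edge lies on at most $(d+|W|)m_0$ of them. Set
\[
b'=(d+|W|)m_0b,\qquad K=|W|b'^2+b'.
\]
Choose an integer $s_0>RK$ with $(2s_0)^d>2K$, and let $s=s_0+Rm_0+2$. For (i), follow a nearest-neighbor path of $\Z^d$ that stays within distance $2$ of the segment, using reference paths.

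For (ii), let $n\in\Z^d$ be within distance $1$ of the curve, and let $Q(n)$ be the cube of $\Z^d$ with center $n$ and radius $s_0$. The reference paths starting in $Q(n)$ lie in $D'$, so at most $b'$ of them meet both $U$ and its complement. The set $\{n'\in Q(n);\ o_{n'}\in U\}$ is thus joined to the rest of $Q(n)$ by at most $b'$ edges. Either this set or its complement in $Q(n)$ has at most $b'^2$ elements. Moreover, at most $b'$ vertices $(n',w)$ with $n'\in Q(n)$ are on the other side of the cut from $o_{n'}$. Therefore either $U$ or its complement has at most $K$ vertices in $Q(n)\times W$.

Two cubes whose centers are at distance $1$ share more than $2K$ vertices, so the same alternative holds for both. At the start of the curve, the cube contains no vertex of $U$. Moving along the curve, we conclude that $U$ has at most $K$ vertices in $Q([x])\times W$. If the component of $x$ had more than $K$ vertices, it would contain a connected set of $K+1$ vertices including $x$. This set would lie in $Q([x])\times W$, since $s_0>RK$, which is a contradiction.
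\end{proof}

\end{document}
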